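# Kodaira fibrations of minimal fibre genus over a very general curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least fibre genus of a non-isotrivial smooth family of curves over a very general curve $C$ of genus $g\ge 8$ is $1+2^{g-1}(4g-3)$. The same holds after removing any number of very general points from $C$. We show that every such family is a finite cover of the product branched along the diagonal, and that such a cover has degree at least $2^{g+1}$. The minimum is attained by non-Galois covers with extra-special monodromy group.

## 0. Introduction

A *family* over a smooth complex curve $B$ is a smooth proper morphism $\pi\colon\mathcal S\to B$ whose fibres are connected curves of genus $h\ge2$. It is *isotrivial* if all its fibres are isomorphic. A non-isotrivial family over a compact curve is a *Kodaira fibration*.

The classical examples [Ko, Pa] are obtained by covering a fixed curve $C$ with branching at a moving point. Their base is usually an étale cover of $C$, but at the cost of larger fibres it can be taken to be $C$ itself. So every curve of genus at least $2$ carries a Kodaira fibration. One can then ask how large the fibres must be when $C$ has no special features.

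**Definition 0.1.** A pointed curve $(C,p_1,\dots,p_n)$ of genus $g$ is *very general* if its moduli point lies on no proper subvariety of $\mathcal M_{g,n}$ defined over $\overline{\mathbb Q}$. We write $C^\circ=C-\{p_1,\dots,p_n\}$.

Landesman and Litt [LL] proved that a non-isotrivial family over a very general $C^\circ$ has $h\ge\sqrt{g+1}$. In their closing section they ask for the least $h$ such that the generic curve of genus $g$ maps non-constantly to $\mathcal M_h$. We answer this question for the geometric generic curve, equivalently for a very general complex curve, when $g\geq 8$.

**Main Theorem** (see Theorems 2.4, 4.9 and Section 5). *Let $(C,p_1,\dots,p_n)$ be very general, with $g\ge8$ and $n\ge0$. If $\pi\colon\mathcal S\to C^\circ$ is a non-isotrivial family of fibre genus $h$, then*
$$h\ \ge\ 1+2^{g-1}(4g-3).$$
*In addition:*

**(1)** *There is a morphism $f\colon\mathcal S\to C$ such that $(\pi,f)\colon\mathcal S\to C^\circ\times C$ is finite, ramified over the diagonal $\Delta$, and unramified over $C^\circ\times C^\circ-\Delta$. Its degree is at least $2^{g+1}$.*

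**(2)** *The bound is sharp. Every compact curve of any genus $g\ge2$ is the base of a Kodaira fibration with $h=1+2^{g-1}(4g-3)$.*

**(3)** *If $n=0$ and equality holds, then $(\pi,f)$ has degree $2^{g+1}$, and its monodromy group is extra-special of order $2^{2g+1}$.*

To our knowledge, $\sqrt{g+1}$ was the best previous lower bound. In the other direction, Causin and Polizzi [CP, Po] constructed Kodaira fibrations over an arbitrary curve as Galois covers of $C\times C$. Their groups have order $\ell^{2g+1}$, where $\ell$ is a prime dividing $g+1$, so the fibre genera grow at least like $g\,4^g$. Polizzi and Sabatino [PS] found covers with group of order $32$ for $g=2$. Part (2) follows quickly from these constructions. The main work is in the lower bound, which has two independent steps.

**(i)** We show that the family is a branched cover of the product. This is a rigidity statement for holomorphic maps from a *finite cover* of $\mathcal M_{g,n+1}$ to $\mathcal M_h$, with $h$ arbitrary; compare [Fa, Question 4.5]. Maps defined on the moduli space itself were classified for $h\le2g-2$ in [AAS] and for $h\le3\cdot2^{g-3}$ in [DS]. Isometric embeddings of Teichmüller spaces were classified in [BS].

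**(ii)** We bound the degree of a cover branched along the diagonal. The cover need not be Galois, so a bound on the order of its monodromy group would not suffice.

Section 1 contains a counting lemma for covers of surfaces. Section 2 carries out step (ii) and constructs the extremal covers. Section 3 develops the tools on Teichmüller spaces that are used for step (i) in Section 4. The Main Theorem is deduced in Section 5.

**Notation and conventions.**

- $\Sigma$ is a closed oriented surface of genus $g$, and $\Sigma^\circ$ is $\Sigma$ with $n$ punctures. We fix $p\in\Sigma^\circ$ and put $R=\Sigma^\circ-\{p\}$.
- For a surface $Y$ of finite type, $\operatorname{Mod}(Y)$ is the mapping class group fixing the punctures and the boundary pointwise. $T_a$ is the Dehn twist about $a$.
- $\mathcal T(Y)$ is the Teichmüller space, with boundary circles treated as punctures.
- $\overline Y$ is the closed surface obtained by filling all holes of $Y$, and $\operatorname{Br}(Y)=\ker(\operatorname{Mod}(Y)\to\operatorname{Mod}(\overline Y))$.

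## 1. Topological preliminaries: systems of loops and finite covers

In this section $E\to R$ is a covering space of finite degree $d$, not necessarily connected.

**Definition 1.1.** A *system* is a sequence $A=(\alpha_1,\dots,\alpha_k)$ of simple loops in $\Sigma^\circ$ based at $p$, disjoint away from $p$, such that $Y_A=R-\bigcup\alpha_i$ is connected. It is *tidy* if cutting along $\alpha_1,\dots,\alpha_j$ gives a surface with connected boundary for every even $j$ with $0<j\le k$.

In a tidy system, the surface cut along $\alpha_1,\dots,\alpha_j$ has two boundary circles when $j$ is odd. For every $j$, each boundary circle contains a side of $\alpha_j$. Every tidy system extends to one of length $2g$.

Let $\nu(A)$ be the number of components of $E$ over $Y_A$. Put
$$D(A,\beta)=\nu(A\beta)-\nu(A)\ge0,\qquad \delta(A)=\min_\beta D(A,\beta),$$
where $\beta$ ranges over the loops such that $A\beta$ is a system. The next lemma is a relative of Scott's inequality for triples of matrices [Sc].

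**Lemma 1.2.** *Let $A\alpha\beta$ be a system. Suppose that a side of $\alpha$ and a side of $\beta$ are consecutive on the boundary of the cut surface. Let $\gamma$ be the loop which cuts off a triangle with these two sides. Then*
$$D(A\alpha,\beta)\ge D(A,\beta)+D(A,\gamma).$$

*Proof.* Let $Y$ be $Y_{A\alpha\beta}$ with the closed triangle removed. Let $U$ be the space of locally constant real functions on $E|_Y$, so that $\dim U=\nu(A\alpha\beta)$. For $u\in U$ and a lift $\tau$ of the triangle, let $u_\alpha(\tau),u_\beta(\tau),u_\gamma(\tau)$ be the values of $u$ across the three sides of $\tau$. Since $Y$ is connected, the sum of $u$ over a fibre is constant. Hence
$$\sum_\tau u_\alpha(\tau)=\sum_\tau u_\beta(\tau)=\sum_\tau u_\gamma(\tau).\tag{1}$$

Let $U_\alpha\subset U$ be defined by $u_\beta=u_\gamma$, define $U_\beta,U_\gamma$ similarly, and let $U_0$ be their intersection. These four spaces have dimensions $\nu(A\alpha)$, $\nu(A\beta)$, $\nu(A\gamma)$ and $\nu(A)$. It suffices to show that the first three are linearly independent modulo $U_0$.

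Suppose $u+v+w=0$, with $u\in U_\alpha$, $v\in U_\beta$ and $w\in U_\gamma$. Then
$$u_\alpha-u_\gamma=v_\beta-v_\gamma=w_\gamma-w_\alpha=:J.$$
Applying (1) to $uv$ and comparing the sides $\beta,\gamma$ gives $\sum_\tau u_\gamma J=0$. Applying it to $u^2$ and comparing $\alpha,\gamma$ gives $\sum_\tau(2u_\gamma J+J^2)=0$. Thus $J=0$, so $u,v,w\in U_0$. ∎

**Proposition 1.3.** *Let $A$ be a tidy system of length $k<2g$.*

**(1)** *We have $d\ge\nu(A)+(2^{2g-k}-1)\,\delta(A)$.*

**(2)** *Suppose that $k$ is odd, $k+1<2g$, and $D(A,\beta)\ge1$ whenever $A\beta$ is tidy. Then $\delta(A\alpha)\ge1$ whenever $A\alpha$ is tidy.*

*Proof.* Let $A\alpha$ be tidy and let $A\alpha\beta$ be a system. In the surface cut along $A\alpha$, every boundary circle contains a side of $\alpha$. We can therefore slide an endpoint of $\beta$ along the boundary until it is next to such a side. This does not change $\nu(A\alpha\beta)$, and Lemma 1.2 now applies. In particular $\delta(A\alpha)\ge2\delta(A)$.

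For (1), extend $A$ to a tidy system of length $2g$, add up the increments of $\nu$, and use $\nu\le d$.

For (2), the surface cut along $A$ has two boundary circles, and $\alpha$ joins them. Hence exactly one of the other two sides $\beta,\gamma$ of the triangle joins them. That side extends $A$ to a tidy system, so $D(A,\beta)+D(A,\gamma)\ge1$. ∎

## 2. Diagonal covers of small degree

### 2.1. Braid relations

**Definition 2.1.** A *diagonal cover* is a finite covering space of $\Sigma^\circ\times\Sigma^\circ-\Delta$ whose restriction $E$ to $\{p\}\times R$ is connected, and whose monodromy $\mathsf z$ around $\Delta$ is non-trivial.

Fix a base point $(p,q)$. Let $\alpha$ be a simple loop at $p$ avoiding $q$, and let $y$ be a loop at $q$ avoiding $p$. Write $\mathsf x$ and $\mathsf y$ for the monodromies of $\alpha\times\{q\}$ and $\{p\}\times y$. We use three standard relations.

- **(B1)** If $\alpha$ and $y$ are disjoint, then $\mathsf x$ and $\mathsf y$ commute.
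- **(B2)** If they cross exactly once, then $[\mathsf x,\mathsf y]$ is the monodromy of a small circle around $p$. The circle is reached from $q$ by following part of $y$ and then running alongside $\alpha$, without crossing it. In particular, $[\mathsf x,\mathsf y]$ is conjugate to $\mathsf z^{\pm1}$.
- **(B3)** If $q$ is close to $p$ and $y$ is a parallel copy of $\alpha$, then $\mathsf x\mathsf y$ commutes with the monodromy of the small circle through $q$ around $p$.

The first two describe how the torus $\alpha\times y$ meets $\Delta$. The third says that the fibre class is central in the fundamental group of the normal circle bundle of $\Delta$.

### 2.2. The lower bound

In the next two propositions, $g\ge8$ and we are given a diagonal cover of degree $d\le9\cdot2^{g-2}$.

**Proposition 2.2.** *Let $(\alpha)$ be a system with $\nu(\alpha)=1$, and let $N_\alpha$ be an annular neighbourhood of $\alpha$. Then $E$ has abelian monodromy over $N_\alpha-\{p\}$.*

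*Proof.* Choose a tidy system $A=(\alpha_1,\dots,\alpha_k)$ with $\alpha_1=\alpha$, $\nu(A)=1$ and $k$ maximal. Let $k'$ be the least even integer $\ge k$. Maximality and Proposition 1.3 give $d\ge2^{2g-k'}$. As $d<2^{g+2}$, we get $k'\ge g-1$. Thus $k\ge g-2$, and $k\ge7$ when $g=8$. In all cases
$$d\le 9\cdot 2^{g-2}<2\cdot3^{k-1}.\tag{2}$$

Take $q\in Y_A$. Let $\mathsf x_j$ be the monodromy of $\alpha_j$, and put $H_j=\langle\mathsf x_1,\dots,\mathsf x_j\rangle$. By (B1), $H_k$ centralizes the monodromy group of $E$ over $Y_A$, which is transitive. Hence $H_k$ acts freely and $|H_k|\le d$.

Let $y_j$ be a loop at $q$ crossing $\alpha_j$ once and missing the other $\alpha_i$. Then $\mathsf y_j$ centralizes $H_{j-1}$ but not $\mathsf x_j$. So the chain $1\subset H_1\subset\dots\subset H_k$ is strictly increasing. By (2), there is $j\ge2$ with $[H_j:H_{j-1}]=2$.

For this $j$, the element $\mathsf x_j$ normalizes $H_{j-1}$ and $\mathsf y_j$ centralizes it. Therefore $[\mathsf x_j,\mathsf y_j]$ commutes with $\mathsf x_1$. By (B2), this commutator is the monodromy of a circle around $p$ reached along a path in $Y_A$.

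Move $q$ along this path until it is close to $p$. We find that $\mathsf x_1$ commutes with the monodromy $\mathsf z$ of the small circle. By (B3), so does the monodromy of a parallel copy of $\alpha$. That copy and the small circle generate $\pi_1(N_\alpha-\{p\})$. ∎

**Proposition 2.3.** *There is a system $(\alpha_1,\dots,\alpha_{2g})$ with $\nu(\alpha_i)=1$ for all $i$.*

*Proof.* Let $E_1,\dots,E_m$ be the isomorphism classes in the orbit of $E$ under $\operatorname{Mod}(R)$. This group is transitive on non-separating simple loops at $p$. So, for the cover $\bigsqcup E_l$, the number $D(\emptyset,\beta)=\delta$ is independent of $\beta$. Proposition 1.3 gives $md\ge(4^g-1)\delta$, whence $2g\delta<m$.

Fix any system of length $2g$. Each of its loops disconnects at most $\delta$ of the $E_l$, so some $E_l$ is disconnected by none of them. Transport the system by a mapping class taking $E_l$ to $E$. ∎

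**Theorem 2.4.** *Let $g\ge8$. Every diagonal cover has degree $d\ge2^{g+1}$. More precisely:*

**(1)** *If $d\le9\cdot2^{g-2}$ and $e\geq 2$ is the largest length of a cycle of $\mathsf z$, then $\mathsf z$ has at least $e^g$ cycles of length $e$.*

**(2)** *If $n=0$ and $d=2^{g+1}$, then the monodromy group is extra-special of order $2^{2g+1}$.*

*Proof.* (1) Take the system of Proposition 2.3, let $Z$ be a regular neighbourhood of it, and take $q$ close to $p$. By Proposition 2.2, $\mathsf z$ is central in the image of $\pi_1(Z-\{p\},q)$. By (B3), it commutes with each $\mathsf x_i$. Choose the dual loops $y_j$ inside $Z$. Then
$$[\mathsf x_i,\mathsf y_i]=\mathsf z^{\pm1},\qquad[\mathsf x_i,\mathsf y_j]=1\quad(i\ne j).$$

Let $W\subset\mathbb C^d$ be the eigenspace of $\mathsf z$ for a primitive $e$-th root of unity. Its dimension is the number of $e$-cycles. The $e^{2g}$ operators
$$\mathsf y_1^{m_1}\cdots\mathsf y_{2g}^{m_{2g}}\in\operatorname{End}(W),\qquad 0\le m_j<e,$$
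are simultaneous eigenvectors for conjugation by the $\mathsf x_i$, with distinct systems of eigenvalues. Hence $(\dim W)^2\ge e^{2g}$. This proves (1) and the bound on $d$.

(2) Now $\mathsf z$ is an involution without fixed points and $\dim W=2^g$. The monodromy group $G$ is generated by the $\mathsf x_i$, the $\mathsf y_j$ and $\mathsf z$. It acts faithfully on $W$ by signed permutation matrices.

The monomials in the $\mathsf y_j$ form a basis of $\operatorname{End}(W)$, and by symmetry so do those in the $\mathsf x_i$. The elements $\mathsf y_j^2$ and $[\mathsf y_j,\mathsf y_l]$ commute with all $\mathsf x_i$, so they equal $\pm1$. Both bases therefore consist of eigenvectors for conjugation by the $\mathsf y_j$. The eigenspaces are lines, so the two bases agree up to sign and order.

Thus $G$ consists of the $2\cdot4^g$ signed monomials. Its centre is $\{\pm1\}$, with elementary abelian quotient. ∎

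### 2.3. Covers of degree $2^{g+1}$

**Proposition 2.5.** *For $n=0$ and every $g\ge2$ there is a diagonal cover of degree $2^{g+1}$ in which $\mathsf z$ is an involution without fixed points.*

*Proof.* Let $G$ be the central product of $g$ dihedral groups of order $8$. It is generated by involutions $r_j,t_j$ ($1\le j\le g$) and a central involution $\mathsf z$. We have $[r_j,t_j]=\mathsf z$, and all other pairs of generators commute. Commutators define a symplectic form $(\,,)$ on $G/\langle\mathsf z\rangle=\mathbb F_2^{2g}$.

The group $\pi_1(\Sigma\times\Sigma-\Delta)$ is generated by the meridian and by standard braids $\rho_{ij},\tau_{ij}$, in which the $i$-th point moves. By the presentation in [PS, Section 2], sending these to $\mathsf z,r_{ij},t_{ij}\in G$ defines a homomorphism provided that
$$\sum_j(r_{1j},t_{1j})=\sum_j(r_{2j},t_{2j})=1,$$
$$(r_{1j},t_{2k})=(t_{1j},r_{2k})=\delta_{jk},\qquad(r_{1j},r_{2k})=(t_{1j},t_{2k})=0.$$

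For odd $g$, take $r_{ij}=r_j$ and $t_{ij}=t_j$, as in [CP, Po]. For even $g$, make this choice for $j\ge3$, and use the genus two solution of [PS, Section 3] on the first two handles:
$$(r_{11},t_{11},r_{12},t_{12})=(r_1,\,t_1,\,r_2t_1,\,r_1t_2),$$
$$(r_{21},t_{21},r_{22},t_{22})=(r_1t_2,\,r_2t_1,\,r_2,\,t_2).$$
Both sums equal $g$ in the first case and $1+(g-2)$ in the second, so they are $1$ modulo $2$. The remaining conditions are immediate.

In both cases the $r_{2j},t_{2j}$ generate $G$. The subgroup $L=\langle r_1,\dots,r_g\rangle$ has index $2^{g+1}$ and does not contain the central element $\mathsf z$. The action on $G/L$ gives the required cover. ∎

## 3. Analytic preliminaries: equivariant maps of Teichmüller spaces

In this section $R'$ and $W$ are arbitrary hyperbolic surfaces of finite type.

**Definition 3.1.** A *modular map* from $R'$ to $W$ consists of a finite index subgroup $\Gamma\subset\operatorname{Mod}(R')$, a homomorphism $\rho\colon\Gamma\to\operatorname{Mod}(W)$, and a $\rho$-equivariant holomorphic map $F\colon\mathcal T(R')\to\mathcal T(W)$. It *kills* a subgroup $H\subset \operatorname{Mod}(R')$ if $\rho(H\cap\Gamma)$ is finite.

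Point stabilizers in $\operatorname{Mod}(W)$ are finite, since our targets $W$ will have punctures but no boundary. We use the following known facts.

- **(T1)** $\mathcal T(W)$ is a bounded domain with a bounded plurisubharmonic exhaustion function [Kr]. By Riemann's extension theorem and the maximum principle, holomorphic maps from a manifold to $\mathcal T(W)$ therefore extend across proper analytic subsets.
- **(T2)** The Teichmüller metric is the Kobayashi metric [Ro], so holomorphic maps do not increase it. The dual norm is the $L^1$ norm on quadratic differentials.
- **(T3)** Let $B$ be a Riemann surface of finite type. Two non-constant holomorphic maps $\widetilde B\to\mathcal T(W)$ that are equivariant for the same homomorphism of $\pi_1(B)$ coincide [IS].
- **(T4)** Let a multicurve $\sigma$ cut $R'$ into pieces $R_i$, and let $N\geq 1$. Then $\mathcal T(R')/\langle T_a^N:a\in\sigma\rangle$ is the complement of a normal crossing divisor in a complex manifold $Q_\sigma$, on which the groups $\operatorname{Mod}(R_i)$ act. The deepest stratum is $\prod\mathcal T(R_i)$, and $N$-th roots of plumbing parameters are transverse coordinates. See [HK] for $N=1$; the general case follows by extracting roots.

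We also use Liouville's theorem: a bounded holomorphic function on a connected quasi-projective manifold is constant.

**Lemma 3.2.** *Let $F\colon\mathcal T(Y)\times\mathcal T(Z)\to\mathcal T(W)$ be holomorphic and equivariant under a product $\Gamma_Y\times\Gamma_Z$ of finite index subgroups. Then $\Gamma_Y$ or $\Gamma_Z$ has finite image.*

*Proof.* After shrinking the groups, their images are torsion-free and $\mathcal T(Y)/\Gamma_Y$ is a quasi-projective manifold. Suppose $\Gamma_Y$ has infinite image. Choose an algebraic curve $B\subset\mathcal T(Y)/\Gamma_Y$ whose fundamental group surjects.

The maps $F(\cdot,z)$ on $\widetilde B$ are non-constant and have the same monodromy. By (T3) they do not depend on $z$. So the image of $\Gamma_Z$ fixes a point. ∎

Suppose that a curve $c$ separates $R'$ into pieces $Y,Z$ of genus at least $2$. Let $Y^\bullet$ be $Y$ with a disc glued to $c$. The obstruction in the next lemma is a function-theoretic form of the one used by Keel [Ke] to show that the relative dualizing sheaf of $\overline{\mathcal M}_{g,1}$ is not semiample.

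**Lemma 3.3.** *Let $u$ be a bounded holomorphic function on $\mathcal T(R')$ that is invariant under $\operatorname{Mod}(Z)$. Then its extension $u_0$ to the stratum $\mathcal T(Y)\times\mathcal T(Z)$ factors through $\mathcal T(Y^\bullet)$.*

*Proof.* By Liouville's theorem $u_0$ is a function on $\mathcal T(Y)$. Fix a point $X\in\mathcal T(Y)$, with node $x$ and a coordinate $\xi$ centred at $x$. Let $\lambda$ be the derivative of $u_0$ obtained by moving $x$ in this coordinate. We must show that $\lambda=0$.

Fix a compact Riemann surface $X'$ with the genus of $Z$. Choose distinct points $z,w_1,\dots,w_m\in X'$ representing the node and the other holes of $Z$, and a coordinate $\zeta$ centred at $z$. Join $X$ to $X'$ by the plumbing $\xi\zeta=t$. By invariance, the value of $u$ on the resulting surface is independent of the marking on $Z$. Write it as
$$u_0(X)+t\,u_1(z,\zeta,w)+O(t^2).$$

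*The coefficient $u_1$ is independent of $w$.* Plumbing is defined for $|t|$ up to a constant times the radius of a $\zeta$-disc containing no $w_i$. By Cauchy's estimate, $u_1$, as a function of $w_i$, is bounded near the other $w_j$ and has at most a simple pole at $z$. Since $X'$ has positive genus, this function is constant.

*Dependence on $\zeta$.* Rescaling $\zeta$ rescales $u_1$. If $\zeta'=\zeta+\mu\zeta^2+\cdots$, then on a fixed annulus in the $\xi$-plane the equation $\xi\zeta'=t$ reads
$$\xi+\mu t=t/\zeta+O(t^2).$$
So the surfaces plumbed with $(\xi,\zeta')$ and with $(\xi+\mu t,\zeta)$ are at Teichmüller distance $O(t^2)$. By (T2), the values of $u$ on them differ by $O(t^2)$. The second plumbing takes place at the point $\xi=-\mu t$, so
$$u_1(z,\zeta')=u_1(z,\zeta)-\mu\lambda.$$

If $\lambda\ne0$, the equation $u_1=0$ selects at each $z\in X'$ a $2$-jet of coordinate up to scaling, holomorphically in $z$. This is a holomorphic connection on the tangent bundle of $X'$. That bundle has non-zero degree, a contradiction. ∎

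**Proposition 3.4.** *With $c,Y,Z$ as above, a modular map that kills $T_c$ also kills $\operatorname{Br}(Y)$.*

*Proof.* By (T1), $F$ extends to $Q_c$ for suitable $N$. This gives an equivariant map $F_0\colon\mathcal T(Y)\times\mathcal T(Z)\to\mathcal T(W)$. We first prove:

$(*)$ *The subgroup of $\operatorname{Mod}(Y)$ acting trivially on $\mathcal T(Y^\bullet)$ is killed.*

If $\operatorname{Mod}(Y)$ is killed, both $(*)$ and the proposition are clear. Otherwise Lemma 3.2 shows that $F$ is invariant under a finite index subgroup of $\operatorname{Mod}(Z)$. Then $F_0$ is independent of $\mathcal T(Z)$, by Liouville's theorem.

Average the bounded coordinate functions of $F$ over the cosets of this subgroup. The boundary values do not change, and Lemma 3.3 applies to the averages. Thus $F_0$ factors through $\mathcal T(Y^\bullet)$, which gives $(*)$.

Now let $w$ be a hole of $Y$ other than $c$. Let $b$ bound a pair of pants with $c$ and $w$, and let $Y_0\subset Y$ be the other side of $b$. The twist $T_b$ acts trivially on $\mathcal T(Y^\bullet)$, so it is killed. Applying $(*)$ to $b$ and $Y_0$, we see that the group which pushes the hole $b$ around $Y_0$ is killed.

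That group acts on $\mathcal T(Y^\bullet)$ as the point-pushing group of $w$. By Liouville's theorem, $F_0$ is independent of the position of $w$. This holds for every $w$, so $F_0$ factors through $\mathcal T(\overline Y)$. Hence the image of $\operatorname{Br}(Y)\cap\Gamma$ fixes a point. ∎

**Lemma 3.5.** *If $Y$ has genus at least $2$ and $a$ is a boundary circle, then every homomorphism from a finite index subgroup of $\operatorname{Br}(Y)$ to $\mathbb Z$ vanishes on the powers of $T_a$.*

*Proof.* The twist $T_a$ is central. By the transfer, as in [Br], it suffices to show that $T_a$ vanishes in $H_1(\operatorname{Br}(Y);\mathbb Q)$.

Let $k$ be the number of holes of $Y$. The group $\operatorname{Br}(Y)$ is the fundamental group of a principal torus bundle over the configuration space of $k$ points in $\overline Y$. The fibre circles represent the boundary twists, and the Euler classes are pull-backs of the Euler class of $\overline Y$ from distinct factors.

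The kernel of the restriction of $H^2(\overline Y^k;\mathbb Q)$ to the configuration space is spanned by the diagonals, whose mixed Künneth components are linearly independent. So these Euler classes remain independent, and the fibre circles vanish in rational homology. ∎

## 4. Families over a very general curve

Throughout this section $g\ge8$, and $\pi\colon\mathcal S\to C^\circ$ is as in the Main Theorem. Let $S$ be its topological fibre and $\rho_0\colon\pi_1(\Sigma^\circ)\to\operatorname{Mod}(S)$ its monodromy. By Liouville's theorem $\rho_0$ has infinite image.

We identify $\pi_1(\Sigma^\circ)$ with the point-pushing subgroup of $\operatorname{Mod}(R)$. The fibres of $\mathcal T(R)\to\mathcal T(\Sigma^\circ)$ are the universal covers of the corresponding punctured curves.

### 4.1. Spreading out

**Proposition 4.1.** *The classifying map of $\pi$ extends to a $\rho_0$-equivariant holomorphic map $F\colon\mathcal T(R)\to\mathcal T(S)$. It is part of a modular map $(\Gamma,\rho,F)$ in which $\Gamma$ is torsion-free, $\rho(\Gamma)$ acts trivially on $H_1(S;\mathbb Z/3)$, and $\rho$ agrees with $\rho_0$ on a finite index subgroup of $\pi_1(\Sigma^\circ)$.*

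*Proof.* As $C^\circ$ is very general, $\pi$ spreads out over a connected variety dominating $\mathcal M_{g,n}$. Taking a multisection gives families of the same topological type, parametrized by a finite étale cover of a Zariski open subset of $\mathcal M_{g,n}$.

It follows that the conjugacy class of $\rho_0$ has a finite index stabilizer in $\operatorname{Mod}(\Sigma^\circ)$. It also follows that, outside a proper analytic subset of $\mathcal T(\Sigma^\circ)$, each fibre of $\mathcal T(R)$ has a $\rho_0$-equivariant holomorphic map to $\mathcal T(S)$. Locally these maps vary holomorphically, and by (T3) they are unique. They therefore glue, and by (T1) they extend to a map $F$ on $\mathcal T(R)$. By (T3) again, $F$ classifies $\pi$ over $C^\circ$.

Consider the group of pairs $(\gamma,m)\in\operatorname{Mod}(R)\times\operatorname{Mod}(S)$ such that
$$\rho_0(\gamma x\gamma^{-1})=m\rho_0(x)m^{-1}\quad\text{for all }x\in\pi_1(\Sigma^\circ).$$
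For such a pair, (T3) gives $F\gamma=mF$. The first projection thus has finite kernel, and its image has finite index. Restrict to the pairs whose entries lie in the level $3$ subgroups, which are torsion-free. The first projection becomes injective, and this defines $\Gamma$ and $\rho$. ∎

### 4.2. Vanishing cycles

Fix $N$ such that $T_a^N\in\Gamma$ for all curves $a\subset R$. An element of $\rho(\Gamma)$ preserving a multicurve preserves each of its curves and each of their sides [Iv, Chapter 1].

**Lemma 4.2.** *Each $\rho(T_a^N)$ is a product of non-zero powers of the twists about the curves of a multicurve $\varphi(a)$, possibly empty. Let $\sigma$ cut $R$ into pieces $R_i$. Then $\varphi(\sigma)=\bigcup_{a\in\sigma}\varphi(a)$ is a multicurve. For each component $W$ of $S-\varphi(\sigma)$ there is a holomorphic map*
$$F_W\colon\textstyle\prod\mathcal T(R_i)\to\mathcal T(W),$$
*equivariant for the actions of the groups $\Gamma\cap\operatorname{Mod}(R_i)$.*

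*Proof.* The map $F$ defines a family of curves with level $3$ structure over $\mathcal T(R)/\Gamma$. Its period map is algebraic [Bo], so by Torelli's theorem the family is algebraic. The level structure ensures stable reduction along each boundary divisor of $Q_\sigma$.

By [JO, Theorem 5.1], a family of smooth curves over the complement of a normal crossing divisor in a regular scheme extends to a stable family if it does so at the generic points of the divisor. Applying this in algebraic charts gives a stable family over $Q_\sigma$.

Near the deepest stratum, each node has an equation $xy=\prod_{a\in\sigma}t_a^{m_a}$. Here the $t_a$ define the boundary divisors, and the integers $m_a\geq0$ are not all zero. By the Picard–Lefschetz formula, $\rho(T_a^N)$ twists $m_a$ times about the corresponding vanishing cycle. So the vanishing cycles are exactly $\varphi(\sigma)$. The marked components of the normalized limit curve give the maps $F_W$. ∎

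We say that $W$ *belongs to* $R_i$ if $\Gamma\cap\operatorname{Mod}(R_i)$ has infinite image in $\operatorname{Mod}(W)$. By Lemma 3.2, $W$ belongs to at most one piece. This relation is *monotone*: if curves are removed from $\sigma$, the component containing $W$ belongs to the piece containing $R_i$.

**Lemma 4.3.** *Let $Y$ be a piece of genus at least $2$ bordering $a\in\sigma$, and let $e\in\varphi(a)$. Then $\Gamma\cap\operatorname{Br}(Y)$ has infinite image on some component of $S-\varphi(\sigma)$ adjacent to $e$. In particular, that component belongs to $Y$.*

*Proof.* Otherwise a finite index subgroup of $\operatorname{Br}(Y)$ acts trivially on the components adjacent to $e$. On their union along $e$ it acts by powers of $T_e$. This gives a homomorphism to $\mathbb Z$ that is non-zero on a power of $T_a$, contrary to Lemma 3.5. ∎

**Lemma 4.4.** *An orientation of a non-separating curve $a\subset R$ determines an orientation of each $e\in\varphi(a)$ with the following property. For every multicurve $\sigma\ni a$, if the piece on the left of $a$ has genus at least $2$, then the component on the left of $e$ belongs to it. The same holds on the right.*

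*Proof.* A *collar* is a subsurface of genus $2$ without punctures that has two boundary circles, one of them $a$. For a collar $Y$, apply Lemma 4.3 to both pieces cut out by $\partial Y$. Exactly one side $s(Y)$ of $e$ belongs to $Y$.

If $Y$ and $Z$ are a left and a right collar with disjoint interiors, then $s(Y)\ne s(Z)$. This follows from Lemma 4.3 for $\partial Y\cup\partial Z$ and monotonicity.

A left collar is a neighbourhood of the left side of $a$, a genus $2$ subsurface with one boundary circle, and an arc tethering the subsurface to $a$. In a surface of genus at least $5$, any two tethered genus $2$ subsurfaces are joined by a sequence in which consecutive terms are disjoint [Pu2, Theorem D].

We apply this to $R$ cut along $a$, which has genus $g-1\ge7$. Two consecutive terms leave room for a right collar disjoint from both, so they have the same value of $s$. Thus $s$ is constant on left collars, and takes the other value on right collars. Orient $e$ accordingly.

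Finally, a piece of genus at least $2$ on a given side of $a$ contains a collar on that side. Add the boundary of this collar to $\sigma$, and use Lemma 4.3 and monotonicity. ∎

### 4.3. An equivariant map in homology

For an oriented non-separating curve $a\subset R$, put
$$v(a)=\sum_{e\in\varphi(a)}[e]\in H_1(S;\mathbb Z).$$
The function $v$ is $\Gamma$-equivariant and changes sign when $a$ is reversed.

**Lemma 4.5.** *Let $r\in\{2,3\}$, and let $a_1,\dots,a_r$ cut $R$ into two pieces $Y,Z$, with $Y$ on the left and $Z$ on the right of every $a_i$. Suppose that both pieces have genus at least $2$, and one has genus at least $4$. Then the $\varphi(a_i)$ have no curve in common, and $\sum v(a_i)=0$.*

*Proof.* Suppose $e\in\varphi(a_i)\cap\varphi(a_j)$ with $i\neq j$. Cut the larger piece into two pieces of genus at least $2$, bordering $a_i$ and $a_j$ respectively. By Lemma 4.3, $e$ is then adjacent to components belonging to three different pieces. This is impossible.

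By Lemma 4.4, every curve of $\bigcup\varphi(a_i)$ has a component belonging to $Y$ on its left and one belonging to $Z$ on its right. These curves therefore bound the union of the components belonging to $Y$. ∎

**Proposition 4.6.** *The function $v$ is induced by a linear map $H_1(\Sigma;\mathbb Z)\to H_1(S;\mathbb Z)$.*

*Proof.* Let $a,a'$ be disjoint, non-isotopic in $R$, and homologous in $\Sigma$. They cut $R$ into two pieces whose genera add up to $g-1\ge7$. If both genera are at least $2$, Lemma 4.5 gives $v(a)=v(a')$. Otherwise choose a homologous curve $a''$ in the larger piece that cuts off genus $2$ with $a$. The lemma applies to $(a,a'')$ and $(a'',a')$, and again $v(a)=v(a')$.

In particular, moving a curve across a puncture does not change $v$. In $\Sigma$, any two homologous non-separating curves are joined by a sequence of homologous curves with consecutive terms disjoint [Pu1, Section 1]. So $v$ is a function of the primitive class $[a]\in H_1(\Sigma;\mathbb Z)$.

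The rest is linear algebra; compare [MP]. Suppose that $x,y$ form a basis of an isotropic direct summand. Then $x,y,-x-y$ are represented by curves cutting $R$ into pieces of genera $2$ and $g-4$. Lemma 4.5 gives
$$v(x+y)=v(x)+v(y).\tag{3}$$

For a pair with $x\cdot y=1$, put $\epsilon(x,y)=v(x+y)-v(x)-v(y)$. Let $x',y'$ be another such pair, orthogonal to the first. Applying (3) to both sides of
$$(x+y)+(x'+y')=(x+y')+(y+x')$$
gives $\epsilon(x,y)=-\epsilon(x',y')$. Three mutually orthogonal pairs force $\epsilon=0$.

So (3) holds, with any signs, for any two members of a symplectic basis. Subtract from $v$ the linear map that agrees with it on one symplectic basis. Any two symplectic bases are related by elementary moves in which each new vector is, up to signs, an old vector or a sum of two old vectors. The difference therefore vanishes on every symplectic basis, and so on every primitive class. ∎

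**Proposition 4.7.** *The map $v$ is non-zero.*

*Proof.* Let $a,a'$ be homologous non-separating curves cutting $R$ into pieces $Y,Z$ of genus at least $2$. Apply Proposition 3.4 to $R$ cut along $a$, the separating curve $a'$, and the maps of Lemma 4.2. We obtain:

$(**)$ *If a component $U$ of $S-\varphi(a)$ contains no curve of $\varphi(a')$, then $\Gamma\cap\operatorname{Br}(Y)$ and $\Gamma\cap\operatorname{Br}(Z)$ have finite image on $U$.*

*Case 1: $\varphi(a)$ is empty for every non-separating $a$.* Then $(**)$ applies with $U=S$, for every pair $a,a'$ and with $p$ on either side. So pushing $p$ within the piece that contains it always has finite image.

Fix such a decomposition of $\Sigma^\circ$. Pass to a finite cover of $\Sigma^\circ$ on whose fundamental group $\rho_0=\rho$. Since $\rho(\Gamma)$ is torsion-free, the monodromy is trivial on each component of the preimage of either piece. The pulled-back family thus extends smoothly over the punctures, and its monodromy factors through the fundamental group of a graph.

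The first Chern class of the Hodge bundle is pulled back from $H^2(\operatorname{Mod}(S);\mathbb Q)$, so it vanishes on this family. A smooth family over a compact curve with Hodge bundle of degree zero is isotrivial, a contradiction.

*Case 2: some $\varphi(a)$ is non-empty.* Choose $a'$ as above, with $Y$ on the left of $a$ and $Z$ on the left of $a'$. Suppose $v=0$. Then the oriented multicurve $\varphi(a)\cup\varphi(a')$ is null-homologous. So there is an integer function on its complementary components that increases by $1$ on crossing any of its curves from right to left.

Let $U$ be a component where this function is maximal. It lies on the left of all its boundary curves. By Lemma 4.4, a boundary curve in $\varphi(a)$ makes $U$ belong to $Y$, and one in $\varphi(a')$ makes it belong to $Z$. By symmetry we may therefore assume $\partial U\subset\varphi(a)$.

Then $U$ is a component of $S-\varphi(a)$ containing no curve of $\varphi(a')$. By $(**)$, the group $\Gamma\cap\operatorname{Br}(Y)$ has finite image on $U$. It also has finite image on the component across any curve of $\partial U$, because that component belongs to $Z$. This contradicts Lemma 4.3. ∎

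### 4.4. The covering map

We recover a map of curves from $v$ by comparing $L^1$ norms. The following lemma is of the same kind as Rudin's equimeasurability theorem [Ru], which Markovic [Ma] applied to quadratic differentials.

**Lemma 4.8.** *Let $\mu$ be a finite complex measure on $\mathbb C^k$. Suppose that $\int(\bar\ell/\ell)\,d\mu=0$ for every non-zero complex affine function $\ell$, where the integrand is taken to be $0$ on $\{\ell=0\}$. Then $\mu=0$.*

*Proof.* Let $\mu_0$ be the image of $\mu$ under a non-zero complex linear form. By hypothesis, its convolution with $\bar w/w$ vanishes. Since $\bar\partial^2(\bar w/w)$ is a non-zero multiple of the Dirac mass, $\mu_0=0$. Every real linear form is the real part of a complex one, so the Fourier transform of $\mu$ vanishes. ∎

**Theorem 4.9.** *There is a morphism $f\colon\mathcal S\to C$ such that $(\pi,f)$ is finite and restricts to a diagonal cover of $C^\circ\times C^\circ-\Delta$.*

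*Proof.* *Step 1: holomorphic forms.* By Poincaré duality, $v$ gives a non-zero $\Gamma$-equivariant map $\iota\colon H^1(\Sigma;\mathbb R)\to H^1(S;\mathbb R)$. The action of $\Gamma$ on $H^1(\Sigma;\mathbb C)$ is irreducible, so $\iota$ is injective.

By the theorem of the fixed part [De], the Hodge components of $\iota$ are flat over $\mathcal T(R)/\Gamma$. The components of types $(1,-1)$ and $(-1,1)$ have non-zero kernels, so they vanish by irreducibility. Thus $\iota$ takes holomorphic forms to holomorphic forms. By Schur's lemma and the Riemann relations, it multiplies the intersection form by a constant $\kappa>0$.

Fix a point of $\mathcal T(R)$ representing $(C,p_1,\dots,p_n,p)$. Its image under $F$ is the fibre $\mathcal S_p$. Write $\tilde\omega=\iota(\omega)$ for $\omega\in H^0(C,K_C)$. Consider the codifferential of $F$,
$$P\colon H^0(\mathcal S_p,2K)\to H^0\big(C,2K_C+p+\textstyle\sum p_i\big).$$
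By (T2), $P$ does not increase $L^1$ norms. Rauch's formula says that the codifferential of the period map is multiplication of forms. Together with the Riemann relations, it gives
$$P(\tilde\omega^2)=\kappa\,\omega^2,\qquad\|\tilde\omega^2\|_1=\kappa\|\omega^2\|_1.$$

Let $\omega\ne0$ and $\psi\in H^0(\mathcal S_p,2K)$. The function
$$t\longmapsto\|\tilde\omega^2+t\psi\|_1-\|\kappa\omega^2+tP\psi\|_1$$
of a real variable is non-negative and vanishes at $0$. It is differentiable at $0$ by dominated convergence. Setting the derivative equal to zero, for both $\psi$ and $i\psi$, gives
$$\int_{\mathcal S_p}\psi\,\frac{\overline{\tilde\omega}}{\tilde\omega}=\int_C(P\psi)\,\frac{\bar\omega}{\omega}.\tag{4}$$

*Step 2: the map on a fibre.* Choose a basis $\eta,\omega_2,\dots,\omega_g$ of $H^0(C,K_C)$. Let $\phi=(\omega_i/\eta)_i$ and $\tilde\phi=(\tilde\omega_i/\tilde\eta)_i$ be the associated rational maps to $\mathbb C^{g-1}$. Every $\omega$ has the form $\ell(\phi)\eta$ with $\ell$ affine, and then $\tilde\omega=\ell(\tilde\phi)\tilde\eta$. By (4) and Lemma 4.8 we have an equality of measures
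$$\tilde\phi_*\big(\psi\,\overline{\tilde\eta}/\tilde\eta\big)=\phi_*\big((P\psi)\,\bar\eta/\eta\big).\tag{5}$$

For $\psi=\tilde\eta^2$ this reads $\tilde\phi_*|\tilde\eta|^2=\kappa\,\phi_*|\eta|^2$. Comparing supports shows that $\tilde\phi$ and $\phi$ have the same image curve. As $C$ is not hyperelliptic, $\tilde\phi=\phi\circ f_p$ for a non-constant map $f_p\colon\mathcal S_p\to C$.

Write $\tilde\eta=u\,f_p^*\eta$ with $u$ meromorphic. The same equality of measures gives
$$\sum_{s\in f_p^{-1}(y)}|u(s)|^2=\kappa$$
for general $y\in C$. Taking the Laplacian in $y$ shows that $u$ is constant. Now (5) becomes
$$P=(\bar u/u)\,(f_p)_*,\tag{6}$$
where $(f_p)_*$ is the trace of quadratic differentials.

*Step 3: branch points and uniqueness.* Let $d=\deg f_p$. By the Hurwitz formula, $2d<2h-2$. So every effective divisor of degree at most $2d$ imposes independent conditions on $H^0(\mathcal S_p,2K)$.

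Suppose that $f_p$ has ramification index $e\ge2$ at a point $s$ over $y$. Choose $\psi$ vanishing to order exactly $e-2$ at $s$, and to order at least $e'-1$ at each other point of index $e'$ over $y$. The trace of $\psi$ has a pole at $y$. By (6), $y\in\{p,p_1,\dots,p_n\}$.

For general $y$, the functional $\psi\mapsto(P\psi)(y)$ is a combination of the evaluations at the points of $f_p^{-1}(y)$, with non-zero coefficients. By the independence just noted, $P$ determines this set of $d$ points. Hence $P$ determines $f_p$.

*Step 4: descent.* The map $F$ is equivariant under all of $\pi_1(\Sigma^\circ)$. So $P$, and therefore $f_p$, depends only on $p\in C^\circ$ and not on the marking. The formula for $\tilde\phi$ shows that the $f_p$ form a meromorphic map $f\colon\mathcal S\to C$. It is holomorphic because $C$ has positive genus.

The map $(\pi,f)$ is finite, and by Step 3 it is unramified over $C^\circ\times C^\circ-\Delta$. It is algebraic by Riemann's existence theorem. If it were unramified over $\Delta$, every fibre would be a cover of $C$ of degree $d$ branched only over the $p_i$. There are finitely many such covers, so $\pi$ would be isotrivial. ∎

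## 5. Geometrical application: the minimal fibre genus

*Proof of the Main Theorem.* Part (1) is Theorem 4.9 together with Theorem 2.4.

Let $d$ be the degree of $(\pi,f)$, and let $r$ be $d$ minus the number of cycles of $\mathsf z$. The Hurwitz formula for $\mathcal S_p\to C$ gives
$$2h-2\ge d(2g-2)+r.$$
If $d>9\cdot2^{g-2}$, then
$$2h-2>2^{g+1}(2g-2)+2^{g-2}(2g-2)>2^g(4g-3).$$
Otherwise Theorem 2.4 gives $d\ge2^{g+1}$ and $r\ge2^g$, so
$$2h-2\ge2^{g+1}(2g-2)+2^g=2^g(4g-3).$$
This is the required bound. Equality forces $d=2^{g+1}$, so part (3) follows from Theorem 2.4 (2).

For part (2), let $C$ be any compact curve of genus $g\ge2$. The cover of Proposition 2.5 extends to a finite branched cover $\mathcal S\to C\times C$. Near each point over $\Delta$ it has the local equation $w^2=y-x$. Thus $\mathcal S$ is smooth, and its first projection is a smooth family with connected fibres. The Hurwitz formula gives $2h-2=2^g(4g-3)$.

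The fibre over $p$ maps to $C$ with $p$ as its only branch point. By de Franchis' theorem a fixed curve has finitely many non-constant maps to $C$, so the family is not isotrivial. Restricting it to $C^\circ$ proves sharpness for every $n$. ∎

**Remark 5.1.** For $2\le g\le7$ we obtain only the upper bound $1+2^{g-1}(4g-3)$. The hypothesis $g\ge8$ is used in inequality (2) and in the choice of subsurfaces in Sections 4.2 and 4.3.

**Remark 5.2.** The lower bound applies a fortiori to families over the generic curve that are defined over the function field of $\mathcal M_g$. The extremal families depend on a finite choice, so they are defined over a finite extension of that field. We do not claim that the minimum is attained without this extension.
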